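\documentclass[11pt,a4paper]{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\C{\mathbb{C}}
\def\G{\mathcal{G}}
\def\q{{/\!/}}
\def\op{\mathrm{op}}
\def\Sp{\mathrm{Sp}}
\def\SL{\mathrm{SL}}

\title{The Baum--Connes conjecture for lattices in $p$-adic groups of rank two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Gamma$ be a group acting properly and cocompactly on a locally finite Euclidean building of type $\tilde A_2$, $\tilde C_2$ or $\tilde G_2$. We prove that $\Gamma$ satisfies the Baum--Connes conjecture. This covers every lattice in a simple $p$-adic group of rank two, such as $\Sp_4(\Q_p)$ or $G_2(\Q_p)$, and it shows that the $K$-theory ranks of $C^*_r(\Gamma)$ are given by the extended quotient of the building.

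The main step is a Haagerup inequality with subexponential constant: convolution by a function $f$ supported in a ball of radius $R$ has norm at most $\exp(CR^{3/4})\|f\|_2$. We obtain it by reflecting a triangle repeatedly about one of its corners and cutting the resulting polygon into fewer triangles.
\end{abstract}

\tableofcontents

\section{Introduction}

The extended quotient was introduced by Baum and Connes \cite{BC} as a geometric model for the $K$-theory of group $C^*$-algebras. For a split $p$-adic group $\G$ of type $B_n$, $C_n$ or $D_n$, Majda, Niblo, Plymen and Wright \cite{MNPW} determine the sectors of the extended quotient attached to the tempered Iwahori-spherical representations, and read off the $K$-theory ranks of that block of $C^*_r(\G)$. In this paper we turn from $\G$ to its lattices.

Let $\Gamma$ be a discrete group acting properly and cocompactly on a Euclidean building $X$. The Baum--Connes conjecture \cite{BCH} asserts that the assembly map
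\[
\mu:K_j^\Gamma(X)\to K_j(C^*_r(\Gamma)),\qquad j=0,1,
\]
is an isomorphism. The left-hand side is computed rationally by the extended quotient $X\q\Gamma$, so the conjecture is exactly what is needed for sectors to describe the $K$-theory of $\Gamma$.

Kasparov and Skandalis \cite{KS} showed that $\mu$ is injective, and Lafforgue \cite{Laf} proved the conjecture for $\G$ itself. Surjectivity for lattices of higher rank is a long-standing problem. These groups have property (T), so the theorem of Higson and Kasparov \cite{HK} does not apply. Lafforgue showed that it would suffice to prove the rapid decay property of Haagerup and Jolissaint \cite{Haa,Jol}, which Valette \cite{Val} conjectures for all cocompact lattices.

Ramagge, Robertson and Steger \cite{RRS} proved rapid decay for buildings of type $\tilde A_2$. Their argument was adapted to some real groups and products by Lafforgue \cite{Laf00} and Chatterji \cite{Cha}, and to complexes of equilateral triangles by Barr\'e and Pichot \cite{BP}. Talbi \cite{Tal} investigated its reach in other buildings. As far as we know, the Baum--Connes conjecture has remained open in the other two irreducible types of dimension two. We settle it.

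\begin{theorem}\label{main}
Let $\Gamma$ be a discrete group acting properly and cocompactly by simplicial automorphisms on a locally finite Euclidean building $X$ of type $\tilde A_2$, $\tilde C_2$ or $\tilde G_2$. Then $\Gamma$ satisfies the Baum--Connes conjecture.
\end{theorem}

\begin{corollary}\label{lattices}
Let $F$ be a non-archimedean local field and let $\G$ be the group of $F$-points of an almost simple $F$-group of $F$-rank two. Every cocompact lattice in $\G$ satisfies the Baum--Connes conjecture. If $F$ has characteristic zero then every lattice in $\G$ does.
\end{corollary}

\begin{corollary}\label{sectors}
Under the hypotheses of Theorem \ref{main},
\[
K_j(C^*_r(\Gamma))\otimes\C\cong\bigoplus_i H_{j+2i}(X\q\Gamma,\C).
\]
If $\Gamma$ is torsion-free then $K_0(C^*_r(\Gamma))\cong\Z\oplus H_2(\Gamma,\Z)$ and $K_1(C^*_r(\Gamma))\cong H_1(\Gamma,\Z)$, and $C^*_r(\Gamma)$ has no idempotents other than $0$ and $1$.
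\end{corollary}

The building need not come from an algebraic group, so Theorem \ref{main} also applies to the lattices on exotic $\tilde C_2$ buildings of \cite{Ess,TW}. It is deduced from the following inequality. Fix a vertex $o\in X$ and put $\ell(\gamma)=d(o,\gamma o)$.

\begin{theorem}\label{decay}
Under the hypotheses of Theorem \ref{main} there is a constant $C$ such that
\[
\|f\|_{\op}\le e^{CR^{3/4}}\|f\|_2
\]
for all $R\ge1$ and all $f\in\C\Gamma$ supported in $\{\ell\le R\}$. Here $\|\cdot\|_\op$ is the norm of $C^*_r(\Gamma)$.
\end{theorem}

Rapid decay would give a polynomial in place of $e^{CR^{3/4}}$, and we do not prove that. The weaker bound is nevertheless enough for $K$-theory. Our argument is two-dimensional, and it says nothing about lattices of rank three or more.

\bigskip

As in \cite{RRS}, the inequality reduces to a bound for trilinear forms attached to triangles in $X$. In type $\tilde A_2$ these triangles are flat and equilateral, and the form is bounded by doubling a triangle along a side. In types $\tilde C_2$ and $\tilde G_2$ the triangles may be curved, and doubling need not simplify them.

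We instead glue seven copies of a triangle around one corner. If neighbouring copies tend to coincide over a large region, then that region can be discarded and the triangle shrinks. If not, the total angle at the corner exceeds $\pi$, so the two sides which meet there can be merged into one. The resulting polygon can be cut into six triangles with no more total area than the original seven. The new triangles may be larger than the old one, but any concave power of the area decreases on average, and this closes the induction.

The paper is organised as follows. Section \ref{prelim} collects the geometry of triangles in a two-dimensional building. In Section \ref{forms} we attach multilinear forms to polygons and show how to compare them. Section \ref{fans} contains the gluing construction, and Section \ref{estimate} uses it to bound the form of a triangle. In Section \ref{applications} we prove the results stated above and compute the $K$-theory of torsion-free lattices in $\Sp_4$ and $G_2$.

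\section{Preliminaries}\label{prelim}

Let $X$ and $\Gamma$ be as in Theorem \ref{main}. Until Section \ref{applications} we assume that $\Gamma$ preserves the types of vertices. The letter $C$ denotes constants which depend only on $X$ and $\Gamma$, and which may change from line to line. Our reference for CAT(0) geometry is \cite{BH}.

\subsection{Discs and immersions}

The building is a CAT(0) space. Its chambers are Euclidean triangles whose angles are multiples of $\theta=\pi/m$, where $m=3,4$ or $6$. The link of a vertex is a metric graph with no cycle shorter than $2\pi$. Hence
\begin{equation}\label{girth}
\parbox{0.82\textwidth}{two distinct non-backtracking paths in a link which have the same endpoints have total length at least $2\pi$.}
\end{equation}

Consider a triangulated closed disc $D$ whose vertices have types, with all three types occurring in each $2$-simplex. We call the $2$-simplices chambers, give each the metric of a chamber of $X$, and write $|D|$ for their number, the \emph{area} of $D$. An \emph{immersion} of $D$ is a type-preserving simplicial map under which any two chambers sharing an edge have distinct images. The target is $X$ unless we say otherwise.

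By a \emph{disc} we always mean such a $D$ which admits an immersion in $X$. An immersion is $1$-Lipschitz, and it maps the link of a vertex to a non-backtracking path. So the angle at each interior vertex of a disc is at least $2\pi$, and discs are CAT(0).

A \emph{sector} at a point will mean an angular sector with its tip at that point, and not a sector of an extended quotient. A subcomplex $K$ of $X$ or of a disc is \emph{closed} if it contains the chambers of every sector of angle less than $\pi$ that is bounded by two edges of $K$. Convex subcomplexes are closed. The set on which two immersions agree is a subcomplex, since types are preserved, and it is closed by \eqref{girth}.

A segment in a disc is \emph{straight} if it bounds a sector of angle exactly $\pi$ at each of its inner points. A straight segment is a geodesic of the disc, and by \eqref{girth} every immersion maps it to a geodesic of $X$. This gives a maximum principle.

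\begin{lemma}\label{max}
Let $P$ be a finite union of polygons and segments in a disc. Let $Z\subseteq P$ be a compact set such that $P$ contains a sector of angle $\pi$ at every point of $P\setminus Z$. A continuous function on $P$ which is convex on straight segments attains its maximum on $Z$. In particular two immersions which agree on $Z$ agree on $P$.
\end{lemma}

\begin{proof}
Among the points where the function is maximal, take one which is farthest from a fixed base point. If it is not in $Z$ then it is the midpoint of a straight segment in $P$. The function is constant on this segment, which contradicts the strict convexity of the squared distance to the base point. For the last statement use the function $d(\phi(\cdot),\phi'(\cdot))$, where $\phi,\phi'$ are the immersions.
\end{proof}

\subsection{Triangles}

An edge path in the boundary of a disc is \emph{concave} if the angle of the disc is at least $\pi$ at each inner vertex of the path. Such a path is a geodesic of the disc. A \emph{triangle} is a disc whose boundary is divided into three concave paths, its \emph{sides}. We denote the corners by $x,y,z$ and the sides by
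\[
a=[x,y],\qquad b=[y,z],\qquad c=[z,x].
\]
The \emph{excess} at a vertex other than a corner is its angle minus $\pi$ if it is on the boundary, and its angle minus $2\pi$ otherwise. The Gauss--Bonnet formula reads
\begin{equation}\label{GB}
\text{(sum of the three corner angles)}+\text{(total excess)}=\pi .
\end{equation}
Each corner angle is therefore at least $\theta$ and less than $\pi$. The total excess is at most $\pi-3\theta\le\pi/2$, and at most three vertices have positive excess.

\begin{lemma}\label{triangle}
Let $D$ be a triangle.
\begin{enumerate}
\item[(a)] An immersion of $D$ is determined by its values at the corners. Each side consists of at most four straight segments joining vertices.
\item[(b)] If $\phi$ is an immersion and $w,w'$ lie on one side, then the arc between them has length at most $2d(\phi(w),\phi(w'))$.
\item[(c)] The diameter of $D$ is at most $C\sqrt{|D|}$.
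\item[(d)] Up to isomorphism there are at most $CA^C$ triangles of area at most $A$.
\item[(e)] Let $D'\subseteq D$ be a triangle with one side contained in $c$, and let $y'$ be the opposite corner. Then $d(y,y')\le C\sqrt{|D|-|D'|}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from Lemma \ref{max} and \eqref{GB}.

For (b), the image of the arc is a broken geodesic $v_0,v_1,\dots,v_k$ with $k\le4$. By \eqref{girth} its angle at $v_i$ is at least $\pi-e_i$, where $e_i$ is the excess. Angle sums in $X$ are at most $\pi$, so by induction the angle $\angle_{v_i}(v_0,v_{i+1})$ is at least $\pi-e_1-\dots-e_i\ge\pi/2$. Hence $d(v_0,v_k)^2\ge\sum d(v_{i-1},v_i)^2$, and (b) follows.

Let $N$ be the perimeter. A geodesic from $y$ which ends outside $c$ can be prolonged: this is clear at an interior point, and a geodesic from $y$ to a point of $a$ or $b$ runs along that side. So every geodesic from $y$ extends to $c$, and the diameter is at most $N$. For $\rho\le d(y,c)$, polar coordinates at $y$ give a $1$-Lipschitz map from the ball $B(y,\rho)$ onto a Euclidean sector of radius $\rho$. Thus
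\begin{equation}\label{ball}
B(y,\rho)\text{ has Euclidean area at least }\theta\rho^2/2 .
\end{equation}
All angles of the Euclidean comparison triangle are at least $\theta$. Writing $|a|,|b|,|c|$ for the lengths of the sides, we get
\begin{equation}\label{fat}
2d(y,c)\ge|a|+|b|-|c|\ge N/C .
\end{equation}
Together these give $N\le C\sqrt{|D|}$, proving (c).

For (d), cut $D$ into a bounded number of Euclidean triangles whose vertices are the corners and the vertices of positive excess. Each piece develops onto a triangle in an apartment, with sides of length at most $C\sqrt A$ and with its corners at vertices. Up to the affine Weyl group there are polynomially many such triangles, and there are boundedly many ways to glue the pieces.

For (e) consider the convex function $\beta(w)=d(w,x)+d(w,z)$ on $D$. It takes its minimum value $|c|$ on $c$. The point $y'$ lies on a geodesic of length at most $N$ from $y$ to $c$, so convexity and \eqref{fat} give
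\[
2\rho:=\beta(y)-\beta(y')\ge d(y,y')/C .
\]
By Lemma \ref{max} the maximum of $\beta$ on $D'$ is attained at a corner of $D'$, hence at $y'$. As $\beta$ is $2$-Lipschitz, the open ball $B(y,\rho)$ misses $D'$. Moreover $\rho\le d(y,c)$ by \eqref{fat}. Now apply \eqref{ball}.
\end{proof}

\subsection{Extracting a triangle from a loop}

It is convenient to count a single vertex as a degenerate triangle, which has area zero and is equal to each of its sides. We call it a \emph{point}.

\begin{lemma}\label{core}
Let $Y$ be $X$ or a disc, and let $K_1,K_2,K_3$ be closed subcomplexes of $Y$. Suppose that there are edge paths $\alpha_i$ in $K_i$ such that $\alpha_1\alpha_2\alpha_3$ is a loop bounding a van Kampen diagram of area at most $A$. Then there is a triangle or point $T$ with $|T|\le A$, and an immersion $T\to Y$ taking the $i$th side into $K_i$.
\end{lemma}

\begin{proof}
We may assume that the $K_i$ have no common vertex, so that none of the paths in such a loop is trivial. Choose the loop and the diagram to have least area, and subject to this least length.

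The diagram has no cut vertex. Indeed a cut vertex splits the loop into two shorter loops, one of which passes through at most one of the three junctions between the $\alpha_i$. Deleting that one leaves a loop of the same form. The loop has length at least three, so the diagram is homeomorphic to a closed disc.

Two adjacent chambers with the same image could be cancelled, so the map to $Y$ is an immersion. Suppose that the angle at an inner vertex of $\alpha_i$ is less than $\pi$. Then the chambers at that vertex map into $K_i$, and we can push $\alpha_i$ across one of them, reducing the area. Hence the three paths are concave.
\end{proof}

\section{The multilinear form of a polygon}\label{forms}

\subsection{Systems and their norms}

All the $\Gamma$-sets below have finitely many orbits. Their stabilisers have order at most $M$, the largest order of a vertex stabiliser. For an invariant function $f$ on such a set $\Omega$ we put
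\[
\int_\Omega f=\sum_{\omega\in\Gamma\backslash\Omega}\frac{f(\omega)}{|\Gamma_\omega|},\qquad \|f\|_2^2=\int_\Omega|f|^2 .
\]
If $\Omega\to\Omega'$ is equivariant, then $\int_\Omega f$ is the integral over $\Omega'$ of the sums of $f$ over the fibres. We use this form of Fubini's theorem freely.

A \emph{system with $k$ sides} is a $\Gamma$-set $\Omega$ with equivariant maps $\sigma_i:\Omega\to\Omega_i$ for $i\in\Z/k$, where $k\ge3$. Its \emph{norm} $\|\Omega\|$ is the maximum of
\[
\int_\Omega\prod_i f_i\circ\sigma_i
\]
over all non-negative invariant functions $f_i$ on $\Omega_i$ with $\|f_i\|_2\le1$.

The immersions of a triangle or point $D$ form a system, in which the $\sigma_i$ are the restrictions to the sides. We write $\|D\|$ for its norm. We have $f_i\le\sqrt M$, and by Lemma \ref{triangle}(a) and (c) the number of orbits is at most exponential in $\sqrt{|D|}$. Therefore
\begin{equation}\label{trivial}
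\log\|D\|\le C+C\sqrt{|D|}.
\end{equation}
Our aim is to improve the exponent $1/2$.

The next lemma says that information which is visible from two adjacent sides can be discarded at no cost.

\begin{lemma}\label{compare}
Let $(\Omega,\sigma_i)$ and $(\Omega',\sigma_i')$ be systems with $k$ sides. Let $\pi:\Omega\to\Omega'$ and $\xi_i:\Omega\to\Xi_i$, for $i\in\Z/k$, be equivariant maps. Suppose that
\begin{enumerate}
\item[(i)] the map $(\pi,\xi_1,\dots,\xi_k)$ is at most $L$-to-one;
\item[(ii)] on each fibre of $\sigma_i$ the triple $(\sigma_i'\pi,\xi_{i-1},\xi_i)$ takes at most $L$ values.
\end{enumerate}
Then $\|\Omega\|\le L^{1+k/2}\|\Omega'\|$.
\end{lemma}

\begin{proof}
Given $f_i$, let $\tilde f_i(s',\xi,\xi')^2$ be the sum of $f_i(s)^2$ over those $s$ on whose fibre the triple in (ii) takes the value $(s',\xi,\xi')$. Put $\bar f_i(s')^2=\sum_{\xi,\xi'}\tilde f_i(s',\xi,\xi')^2$. By (ii) we have $\|\bar f_i\|_2\le\sqrt L\,\|f_i\|_2$. By (i),
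\[
\int_\Omega\prod_i f_i\circ\sigma_i\le L\int_{\omega'\in\Omega'}\ \sum_{\xi_1,\dots,\xi_k}\prod_i\tilde f_i(\sigma'_i\omega',\xi_{i-1},\xi_i)\le L\int_{\Omega'}\prod_i\bar f_i\circ\sigma_i' .
\]
The last step holds because the trace of a product of $k$ matrices is at most the product of their Hilbert--Schmidt norms.
\end{proof}

\subsection{Cutting a polygon into triangles}

Let $Q$ be a disc with boundary vertices $q_0,\dots,q_r$ in cyclic order, where $r\ge2$. Suppose that the boundary arcs $c_j=[q_{j-1},q_j]$ are concave for $1\le j\le r$. We make no assumption on the remaining arc. Let $g_j$ be the geodesic of $Q$ from $q_0$ to $q_j$, so that $g_1=c_1$. Let $P$ be the part of $Q$ enclosed by $c_1,\dots,c_r$ and $g_r$, including these paths.

The restrictions to $P$ of the immersions of $Q$ form a system $\Omega_P$. Its $r+1$ sides are the restrictions to $c_1,\dots,c_r$ and $g_r$.

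\begin{lemma}\label{polygon}
There are $r-1$ triangles or points $T_2,\dots,T_r$ with
\[
\|\Omega_P\|\le\prod_{j=2}^r\|T_j\|,\qquad\sum_{j=2}^r|T_j|\le|Q| .
\]
\end{lemma}

\begin{proof}
The geodesics $g_j$ do not cross one another. They divide $P$ into filled geodesic triangles $P_j$ with sides $g_{j-1},c_j,g_j$ and with disjoint interiors. Let $\Omega_j$ be the system of restrictions to $P_j$.

Given functions $f_j$ for the sides $c_j$, put $F_1=f_1$ and
\[
F_j(s)=\sum_{\psi\in\Omega_j,\ \psi|_{g_j}=s}F_{j-1}(\psi|_{g_{j-1}})\,f_j(\psi|_{c_j}).
\]
By duality $\|F_j\|_2\le\|\Omega_j\|\,\|F_{j-1}\|_2\|f_j\|_2$. An element of $\Omega_P$ is determined by its restrictions to the $P_j$, so $\|\Omega_P\|\le\prod_j\|\Omega_j\|$.

It remains to bound $\|\Omega_j\|$. For a side $g$ of $P_j$, let $K(g)$ be the set of points of $Q$ at which any two immersions that agree on $g$ also agree. This is a closed subcomplex containing $g$.

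Mark one interior point in each chamber of $Q$, avoiding all the $g_j$, and let $A_j$ be the number of marked points in $P_j$. Then $\sum A_j\le|Q|$. Radial projection from the marked points moves each side $g$ of $P_j$ into the $1$-skeleton of $K(g)$, fixing its endpoints. The resulting loop is a product of $A_j$ conjugates of boundaries of chambers, so it bounds a diagram of area at most $A_j$. Lemma \ref{core} now gives an immersion $\iota:T_j\to Q$ with $|T_j|\le A_j$, which takes the three sides into the three sets $K(g)$.

We apply Lemma \ref{compare} with $\pi(\psi)=\psi\circ\iota$. By the definition of $K(g)$, each side of $\psi$ determines the corresponding side of $\pi(\psi)$. In particular $\pi$ is well defined on $\Omega_j$, by Lemma \ref{triangle}(a). For the $\xi_i$ we take the restrictions of $\psi$ to the three pairwise intersections of the sides of $P_j$. Then (ii) holds with $L=1$. A geodesic has angle at least $\pi$ on either side, so $P_j$ contains a sector of angle $\pi$ at each point outside these intersections. By Lemma \ref{max}, (i) also holds with $L=1$. Thus $\|\Omega_j\|\le\|T_j\|$.
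\end{proof}

\section{Folds and fans}\label{fans}

\subsection{The fold along a side}

Let $D$ be a triangle, and let $\phi,\phi'$ be immersions which agree on the side $a$. Their \emph{fold along $a$} is the connected component $F$ of the set $\{\phi=\phi'\}$ which contains $a$. Folds along $b$ are defined in the same way. We call a chamber or edge of $D$ \emph{common} if $\phi$ and $\phi'$ agree on it.

\begin{lemma}\label{fold}
Suppose that $F\neq D$. Then the closure $E$ of $D\setminus F$ is a triangle. One of its sides is $e=E\cap F$, and the other two are segments of $b$ and $c$ ending at $z$. No chamber of $E$ with an edge in $e$ is common.
\end{lemma}

\begin{proof}
By Lemma \ref{triangle}(a) we have $\phi(z)\ne\phi'(z)$. Consider the subdiscs $E$ which are bounded by segments of $b$ and $c$ ending at $z$ together with an edge path $e$, and which satisfy $(D\setminus E)\cup e\subseteq F$. The disc $D$ is one of these. Choose one of least area.

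Suppose that a chamber of $E$ with an edge in $e$ is common. It lies in $F$ and does not contain $z$. On removing it we are left with a disc containing $z$, and possibly a second piece attached to this at a vertex. The boundary of the second piece lies in $F$, apart perhaps from a segment of $b$ or $c$. So the second piece lies in $F$ by Lemma \ref{max}. The disc containing $z$ then contradicts the choice of $E$. This proves the last assertion.

Since the set $\{\phi=\phi'\}$ is closed, it follows that $e$ is concave, so $E$ is a triangle. By \eqref{GB} its angles along $e$ are less than $2\pi$, and those at the ends of $e$ are less than $\pi$. A common edge of $E$ which meets $e$ but does not lie in $e$ would therefore bound, with an edge of $e$, a sector of angle less than $\pi$. That sector would consist of common chambers, which is impossible. Hence $E\cap F=e$.
\end{proof}

The fold is determined by $e$, and by Lemma \ref{triangle}(a) the path $e$ is determined by at most five vertices of $D$. So
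\begin{equation}\label{count}
\text{a triangle $D$ has at most $C|D|^5$ possible folds along each side.}
\end{equation}

\subsection{Straightening a fan}

A \emph{fan} is a sequence $(\phi_1,\dots,\phi_7)$ of immersions of $D$ such that $\phi_i$ and $\phi_{i+1}$ agree on $a$ when $i$ is odd, and on $b$ when $i$ is even. We call this side the $i$th \emph{seam}, and write $F_i$ for the fold of $\phi_i,\phi_{i+1}$ along it. All the $\phi_i$ take the same value at $y$, the \emph{apex} of the fan.

The fans form a system with eight sides,
\[
\sigma_0=(\phi_1|_b,\ \phi_7|_a),\qquad\sigma_i=\phi_i|_c\quad(1\le i\le7).
\]
Note that the two free sides at the apex have been merged into the single side $\sigma_0$. The \emph{outer corners} of the fan are $p_0=\phi_1(z)$, together with $p_i=\phi_i(x)$ for $i$ odd and $p_i=\phi_i(z)$ for $i$ even. The point $p_i$ is determined by $\sigma_i$ and also by $\sigma_{i+1}$, with indices taken modulo $8$.

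\begin{proposition}\label{fan}
Let $1\le S<|D|/2$. Let $\Omega$ be the system of all fans with prescribed folds $F_1,\dots,F_6$, each containing fewer than $S$ chambers. Then there are six triangles or points $T_2,\dots,T_7$ with
\[
\|\Omega\|\le e^{C\sqrt S}\prod_{j=2}^7\|T_j\|,\qquad\sum_{j=2}^7|T_j|\le7|D| .
\]
\end{proposition}

\begin{proof}
We may assume that $\Omega$ is non-empty. For $1\le i\le6$ let $E_i$ and $e_i$ be the triangle and the side given by Lemma \ref{fold} for $F_i$, and let $q_i$ be the corner of $E_i$ between $e_i$ and $c$. Put $E_0=D$, $e_0=b$, $q_0=z$, and $e_7=a$, $q_7=x$.

\medskip\noindent\emph{Step 1: removing the folds.}
For $1\le i\le 6$, one side of $E_{i-1}$ lies in the $i$th seam, and the opposite corner is $q_{i-1}$. Apply Lemma \ref{fold} to this side and to the restrictions of $\phi_i,\phi_{i+1}$ to $E_{i-1}$. The fold is the component of $F_i\cap E_{i-1}$ containing that side, and it is not all of $E_{i-1}$ because $2S<|D|$. We obtain a triangle $D_i\subseteq E_{i-1}$, which depends only on the prescribed folds. Put $D_7=E_6$.

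One side of $D_i$ is a segment $c_i$ of $c$, and another is a segment of $e_{i-1}$ ending at $q_{i-1}$. We claim that the third is a segment of $e_i$ ending at $q_i$. For $i=7$ this is clear. For $i\le6$, each edge of the third side lies in $F_i$ and borders a chamber of $D_i$ on which $\phi_i\neq\phi_{i+1}$. That chamber lies in $E_i$, so the edge lies in $E_i\cap F_i=e_i$. Where this side meets $c_i$, the sector of $D_i$ has angle less than $\pi$ and contains no further common edge. It is therefore the whole sector of $E_i$ at that vertex, and the vertex is the corner $q_i$. This proves the claim.

Let $y_i$ be the corner of $D_i$ opposite $c_i$. Since $|D|-|D_i|<2S$, Lemma \ref{triangle}(e) gives
\begin{equation}\label{near}
d(y,y_i)\le C\sqrt S\quad\text{in }D.
\end{equation}

\medskip\noindent\emph{Step 2: gluing.}
Take disjoint copies of $D_1,\dots,D_7$. Both $D_i$ and $D_{i+1}$ have a side which is a segment of $e_i$ ending at $q_i$. Glue them along the shorter of these two segments, which we call $s_i$. It runs from $q_i$ to $y_i$ or to $y_{i+1}$.

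The result is a disc $Q$ with $|Q|\le7|D|$. Each fan in $\Omega$ gives a map $\psi:Q\to X$ equal to $\phi_i$ on $D_i$, and $\psi$ is an immersion by the last assertion of Lemma \ref{fold}.

The boundary of $Q$ consists of the concave arcs $c_i=[q_{i-1},q_i]$ and one further arc $c_0$. The arc $c_0$ runs from $q_0$ to $y_1$ along $b$, then from each $y_i$ to $y_{i+1}$ along $e_i$, and finally from $y_7$ to $q_7$ along $a$. By \eqref{near} and Lemma \ref{triangle}(b) applied to the $E_i$, the part of $c_0$ between $y_1$ and $y_7$ has length at most $C\sqrt S$.

\medskip\noindent\emph{Step 3: the geodesic $g$ from $q_0$ to $q_7$ passes through some $y_i$.}
Suppose that it does not. Each $s_i$ is concave on both sides, so it is a geodesic, and it cuts $Q$ into two convex pieces. Let $w_i$ be the first point of $g$ on $s_i$, and put $w_0=q_0$ and $w_7=q_7$. The part of $g$ from $w_{i-1}$ to $w_i$ lies in $D_i$.

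The geodesic triangle with vertices $w_{i-1},y_i,w_i$ has angle at least $\theta$ at $y_i$. Hence its angles $\alpha_i$ at $w_{i-1}$ and $\alpha_i'$ at $w_i$ satisfy
\[
\alpha_i+\alpha_i'\le\pi-\theta\qquad(1\le i\le7).
\]
For $1\le i\le6$, the geodesics from $w_i$ to $y_i$ and to $y_{i+1}$ both start along $s_i$ in the same direction. As $g$ is a geodesic, it follows that $\alpha_i'+\alpha_{i+1}\ge\pi$. Summing these inequalities gives $6\pi\le7\pi-7\theta$, which is false because $\theta\ge\pi/6$.

\medskip\noindent\emph{Step 4: comparison.}
Let $P\subseteq Q$ be enclosed by $c_1,\dots,c_7$ and $g$. We apply Lemma \ref{compare} to the map $\Omega\to\Omega_P$ taking a fan to $\psi|_P$, with $\xi_i=p_i$. The building has bounded valence, so there are at most $e^{C\sqrt S}$ edge paths of length at most $C\sqrt S$ from any given vertex.

By Step 3 and \eqref{near}, $\psi|_P$ determines the apex up to $e^{C\sqrt S}$ possibilities. By Lemma \ref{triangle}(a), the apex and the outer corners determine the fan. This gives (i).

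For $1\le i\le7$ the side $\sigma_i$ determines $\psi|_{c_i}$, $p_{i-1}$ and $p_i$. The side $\sigma_0$ determines $p_7$ and $p_0$, and by Step 2 it determines $\psi|_{c_0}$ up to $e^{C\sqrt S}$ possibilities. In turn $\psi|_{c_0}$ determines $\psi|_g$, by Lemma \ref{max} applied to the region between $c_0$ and $g$. This gives (ii).

Thus $\|\Omega\|\le e^{C\sqrt S}\|\Omega_P\|$, and Lemma \ref{polygon} completes the proof.
\end{proof}

\section{The norm of a triangle}\label{estimate}

\subsection{A dichotomy}

\begin{proposition}\label{dichotomy}
Let $D$ be a triangle of area $A>16$. At least one of the following holds.
\begin{enumerate}
\item[(I)] There is a triangle or point $E$ with $|E|\le A-A^{3/4}$ and
\[
\log\|D\|\le\log\|E\|+C\log A .
\]
\item[(II)] There are six triangles or points $T_j$ with $\sum|T_j|\le7A$ and
\[
7\log\|D\|\le\sum_j\log\|T_j\|+CA^{3/8}.
\]
\end{enumerate}
\end{proposition}

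\begin{proof}
Put $\Lambda=\|D\|$ and $S=A^{3/4}<A/2$. Let $f_a,f_b,f_c$ be functions of norm one which attain the maximum $\Lambda$. We abbreviate $f_a(\phi|_a)$ to $f_a(\phi)$, and likewise for $b$ and $c$. Equality holds in the Cauchy--Schwarz inequality for each of the three functions separately, so
\begin{equation}\label{extremal}
\sum_{\phi|_a=s}f_b(\phi)f_c(\phi)=\Lambda f_a(s),\qquad\sum_{\phi|_b=s}f_a(\phi)f_c(\phi)=\Lambda f_b(s).
\end{equation}
Give a fan the weight
\[
\Lambda^{-7}f_b(\phi_1)f_a(\phi_7)\prod_{i=1}^7f_c(\phi_i).
\]
Summing out $\phi_1,\phi_2,\dots$ in turn by means of \eqref{extremal}, we see that the total mass of the fans is $1$.

\medskip\noindent\emph{Large folds.}
Suppose that the fans having some fold with at least $S$ chambers have mass at least $1/2$. By \eqref{count} there are an index $i$ and a subcomplex $F$ with at least $S$ chambers such that the fans with $F_i=F$ have mass $t\ge A^{-C}$. By symmetry we may assume that the $i$th seam is $a$.

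Put $u=f_bf_c/\Lambda$. Summing out the other five immersions by \eqref{extremal}, we find that the pair $(\phi_i,\phi_{i+1})$ has weight $u(\phi_i)u(\phi_{i+1})$. When $f_a(\phi)>0$ define
\[
\nu(\phi)=\frac1{f_a(\phi)}\sum_{\phi'|_F=\phi|_F}u(\phi'),
\]
and put $\nu(\phi)=0$ otherwise. By \eqref{extremal} this is the conditional probability of $\phi|_F$ given $\phi|_a$, for the probability measure $f_au$ on immersions. We have
\[
\int f_au\,\nu\ge t .
\]
Hence the set $\Omega'$ of immersions with $\nu\ge t/2$ has measure at least $t/2$, which gives $\Lambda t/2\le\|\Omega'\|$. On $\Omega'$, each value of $\phi|_a$ is compatible with at most $2/t$ values of $\phi|_F$.

Let $E$ be the triangle of Lemma \ref{fold}, or the point $z$ if $F=D$. Apply Lemma \ref{compare} to the map $\phi\mapsto\phi|_E$ on $\Omega'$, taking for the $\xi_i$ the images of the three corners of $D$. Conditions (i) and (ii) hold with $L=2/t$. So $\Lambda\le(2/t)^{7/2}\|E\|$, and (I) holds.

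\medskip\noindent\emph{Small folds.}
Otherwise, by \eqref{count}, we can prescribe six folds, each with fewer than $S$ chambers, so that the corresponding system $\Omega$ of fans has mass at least $A^{-C}$. The function $f_b(\phi_1)f_a(\phi_7)$ depends only on $\sigma_0$. As a function of $\sigma_0$ it has norm at most $\sqrt M$, as one sees by summing over the two arcs at a given apex. Therefore
\[
\Lambda^7A^{-C}\le\sqrt M\,\|\Omega\| ,
\]
and (II) follows from Proposition \ref{fan}.
\end{proof}

\subsection{The estimate}

In case (II) the new triangles may be larger than $D$, so we cannot simply argue by induction on the area. We use a maximum principle instead.

\begin{theorem}\label{bound}
Every triangle or point $D$ satisfies $\log\|D\|\le C+C|D|^{3/8}$.
\end{theorem}

\begin{proof}
Let $B$ be a large constant, let $\lambda>0$, and put $\Psi(A)=BA^{3/8}+\lambda A^{3/4}$. By \eqref{trivial} the quantity $\log\|D\|-\Psi(|D|)$ attains its maximum $H$ at some $D$. Put $A=|D|$. If $A\le16$ then $H\le C$ by \eqref{trivial}. Otherwise Proposition \ref{dichotomy} applies.

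In case (I) we would have
\[
\tfrac38BA^{1/8}\le\Psi(A)-\Psi(A-A^{3/4})\le C\log A .
\]
This is impossible once $B$ is large enough, and the required size of $B$ does not depend on $\lambda$ or $A$.

In case (II), since $\Psi$ is concave and increasing,
\[
7H+7\Psi(A)\le6H+6\Psi(7A/6)+CA^{3/8}.
\]
Now $6\Psi(7A/6)\le6(7/6)^{3/4}\Psi(A)\le\frac{27}4\Psi(A)$. Hence $H\le CA^{3/8}-\frac14\Psi(A)$, which is negative if $B>4C$.

Thus $H\le C$ for a fixed $B$ and for every $\lambda>0$. Let $\lambda$ tend to zero.
\end{proof}

\section{Applications and examples}\label{applications}

\subsection{The Haagerup inequality}

We prove Theorem \ref{decay}. A function on $\Gamma$ is a sum of boundedly many translates of functions on the type-preserving subgroup, which has finite index. So we may continue to assume that $\Gamma$ preserves types. We may also assume that $R\ge2$.

Let $\Omega$ be the set of triples $(\gamma_1,\gamma_2,\gamma_3)\in\Gamma^3$ for which the points $\gamma_io$ are within distance $R$ of one another. It is a system with sides $\sigma_i=(\gamma_{i-1},\gamma_i)$. Let $K_i$ be the smallest convex subcomplex containing $\gamma_{i-1}o$ and $\gamma_io$. It is contained in a parallelogram in an apartment, and it has at most $CR^2$ vertices.

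The three points are joined in the $K_i$ by a loop of length at most $CR$. As $X$ is CAT(0), this loop bounds a diagram of area at most $CR^2$. By Lemma \ref{core} there is a triangle or point $T$ with $|T|\le CR^2$, and an immersion $\phi$ taking its sides into the $K_i$.

Let $\Omega_T$ be the set of all pairs consisting of a triple in $\Omega$ and such an immersion of $T$, with the same sides $\sigma_i$ as before. Then $\|\Omega\|\le\sum_T\|\Omega_T\|$, and by Lemma \ref{triangle}(d) the sum has at most $R^C$ terms. By Lemma \ref{triangle}(a), the $i$th side of $\phi$ is determined by at most five vertices of $K_i$. So Lemma \ref{compare}, with $\pi=\phi$ and $\xi_i=\gamma_i$, gives $\|\Omega_T\|\le R^C\|T\|$. By Theorem \ref{bound} we conclude that $\|\Omega\|\le e^{CR^{3/4}}$.

Invariant functions of $(\gamma_{i-1},\gamma_i)$ are the same as functions of $\gamma_{i-1}^{-1}\gamma_i$. Applying the bound with $2R$ in place of $R$, we obtain
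\begin{equation}\label{local}
\|f*f'\|_2\le e^{CR^{3/4}}\|f\|_2\|f'\|_2
\end{equation}
whenever both $f$ and $f'$ are supported in $\{\ell\le R\}$.

The restriction on $f'$ is removed by a standard device (see \cite{ChaSurvey}). It suffices to treat a self-adjoint $f$, for which $\|f\|_\op=\lim_k\|f^{*2^k}\|_2^{2^{-k}}$. Iterating \eqref{local} gives
\[
\log\|f\|_\op\le\log\|f\|_2+\sum_{k\ge0}2^{-k-1}C(2^kR)^{3/4}.
\]
The series converges to a constant multiple of $R^{3/4}$. This establishes Theorem \ref{decay}.\qed

\subsection{The Baum--Connes conjecture}

An \emph{unconditional completion} of $\C\Gamma$ is its completion in a Banach algebra norm with the property that $|f|\le|f'|$ implies $\|f\|\le\|f'\|$. We use the following result.

\begin{theorem}[Lafforgue \cite{Laf}]\label{lafforgue}
Let $\Gamma$ act properly and isometrically on a uniformly locally finite Euclidean building $X$, and let $\mathcal A$ be an unconditional completion of $\C\Gamma$. Then the assembly map $K^\Gamma_*(X)\to K_*(\mathcal A)$ is an isomorphism. If the identity of $\C\Gamma$ extends to a continuous map $\mathcal A\to C^*_r(\Gamma)$, then the composite $K^\Gamma_*(X)\to K_*(C^*_r(\Gamma))$ is the Baum--Connes map $\mu$.
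\end{theorem}

It remains to find a completion with the same $K$-theory as $C^*_r(\Gamma)$. The argument is the familiar one for differential seminorms \cite{BlC}. Put
\[
\omega=\exp(\ell^{7/8}),\qquad N_s(f)=\|\omega^sf\|_2,
\]
and let $\mathcal A$ be the completion of $\C\Gamma$ for $N_1$. Decomposing $f$ into annuli of width one and using Theorem \ref{decay}, we get
\begin{equation}\label{embed}
\|f\|_\op\le C_sN_s(f)\qquad\text{for every }s>0 .
\end{equation}
For $u\ge v\ge0$ we have $(u+v)^{7/8}\le u^{7/8}+\frac78v^{7/8}$. Hence
\[
\omega(\gamma\gamma')\le\omega(\gamma)\omega(\gamma')^{7/8}+\omega(\gamma)^{7/8}\omega(\gamma').
\]
Apply \eqref{embed} with $s=1/16$ to $\omega^{7/8}|f|$ and $\omega^{7/8}|f'|$. With $\eta=15/16$ this gives
\[
N_1(f*f')\le C\big(N_1(f)N_\eta(f')+N_\eta(f)N_1(f')\big).
\]
So, after rescaling the norm, $\mathcal A$ is an unconditional completion. By \eqref{embed} it is a dense subalgebra of $C^*_r(\Gamma)$.

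H\"older's inequality gives $N_\eta(f)\le N_1(f)^\eta\|f\|_2^{1-\eta}$, and $\|f\|_2\le\|f\|_\op$. Therefore
\[
N_1(f*f)\le C\,N_1(f)^{1+\eta}\,\|f\|_\op^{1-\eta}.
\]
Replacing $f$ by its $n$th power and taking $n$th roots, we see that each $f\in\mathcal A$ has the same spectral radius in $\mathcal A$ as in $C^*_r(\Gamma)$.

Suppose that $f\in\mathcal A$ is invertible in $C^*_r(\Gamma)$. By density there is $f'\in\mathcal A$ such that $1-f*f'$ and $1-f'*f$ have operator norm less than $1$. Their spectral radii in $\mathcal A$ are then less than $1$, so $f$ is invertible in $\mathcal A$. A dense Banach subalgebra with this property has the same $K$-theory as the ambient algebra \cite[Appendix]{Bost}. Together with Theorem \ref{lafforgue}, this completes the proof of Theorem \ref{main}.\qed

\medskip

For Corollary \ref{lattices}, the Bruhat--Tits building of $\G$ is locally finite and has one of the three types, and $\G$ acts on it properly and cocompactly. In characteristic zero every lattice in $\G$ is cocompact, by a theorem of Tamagawa.

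\subsection{The $K$-theory of lattices}

The extended quotient $X\q\Gamma$ is the disjoint union of the sectors $X^\gamma/Z(\gamma)$, indexed by the conjugacy classes of elements of finite order. The Chern character of \cite{BC} identifies $K^\Gamma_j(X)\otimes\C$ with $\bigoplus_iH_{j+2i}(X\q\Gamma,\C)$, and this gives the first statement of Corollary \ref{sectors}.

If $\Gamma$ is torsion-free then $X/\Gamma$ is a two-dimensional classifying space for $\Gamma$, so its $K$-homology is $H_0\oplus H_2$ in degree $0$ and $H_1$ in degree $1$. The statement about idempotents is the standard consequence of the surjectivity of $\mu$, see \cite{Val}. This proves Corollary \ref{sectors}.

As an example, let $\G$ be $\Sp_4(F)$ or the split group $G_2(F)$, where the residue field of $F$ has $q$ elements. Let $\Gamma$ be a torsion-free cocompact lattice with $n$ orbits of chambers. Property (T) implies that $H_1(\Gamma,\Z)$ is finite, so $K_0(C^*_r(\Gamma))$ is free abelian of rank equal to the Euler characteristic of $X/\Gamma$. Counting simplices gives the ranks in Table \ref{table}.

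\begin{table}[h]
\[
\renewcommand\arraystretch{2.3}
\begin{array}{c|c|c}
\G&\text{rank of }K_0(C^*_r(\Gamma))&K_1(C^*_r(\Gamma))\\
\hline
\Sp_4(F)&\displaystyle n\,\frac{(q-1)(q^3-1)}{(q+1)^2(q^2+1)}&\Gamma/[\Gamma,\Gamma]\\
G_2(F)&\displaystyle n\,\frac{(q-1)^2(q^5-1)}{(q+1)(q^6-1)}&\Gamma/[\Gamma,\Gamma]
\end{array}
\]
\caption{\label{table}The $K$-theory of torsion-free cocompact lattices in $\Sp_4(F)$ and $G_2(F)$.}
\end{table}

In each case the coefficient of $n$ is the formal degree of the Steinberg representation, for the Haar measure giving an Iwahori subgroup volume one. Thus the rank of $K_0$ for the lattice is its covolume times the Plancherel measure of a single point in the tempered Iwahori-spherical spectrum of $\G$.

\begin{thebibliography}{99}

\bibitem{BP} S.~Barr\'e and M.~Pichot, \emph{Intermediate rank and property RD}, preprint, 2007.

\bibitem{BC} P.~Baum and A.~Connes, \emph{Chern character for discrete groups}, in: A f\^ete of topology, Academic Press, 1988, 163--232.

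\bibitem{BCH} P.~Baum, A.~Connes and N.~Higson, \emph{Classifying space for proper actions and $K$-theory of group $C^*$-algebras}, Contemp. Math. 167 (1994), 240--291.

\bibitem{BlC} B.~Blackadar and J.~Cuntz, \emph{Differential Banach algebra norms and smooth subalgebras of $C^*$-algebras}, J. Operator Theory 26 (1991), 255--282.

\bibitem{Bost} J.-B.~Bost, \emph{Principe d'Oka, $K$-th\'eorie et syst\`emes dynamiques non commutatifs}, Invent. Math. 101 (1990), 261--333.

\bibitem{BH} M.~Bridson and A.~Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem{Cha} I.~Chatterji, \emph{Property (RD) for cocompact lattices in a finite product of rank one Lie groups with some rank two Lie groups}, Geom. Dedicata 96 (2003), 161--177.

\bibitem{ChaSurvey} I.~Chatterji, \emph{Introduction to the rapid decay property}, Contemp. Math. 691 (2017), 53--72.

\bibitem{Ess} J.~Essert, \emph{A geometric construction of panel-regular lattices for buildings of types $\tilde A_2$ and $\tilde C_2$}, Algebr. Geom. Topol. 13 (2013), 1531--1578.

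\bibitem{Haa} U.~Haagerup, \emph{An example of a non nuclear $C^*$-algebra, which has the metric approximation property}, Invent. Math. 50 (1979), 279--293.

\bibitem{HK} N.~Higson and G.~Kasparov, \emph{$E$-theory and $KK$-theory for groups which act properly and isometrically on Hilbert space}, Invent. Math. 144 (2001), 23--74.

\bibitem{Jol} P.~Jolissaint, \emph{Rapidly decreasing functions in reduced $C^*$-algebras of groups}, Trans. Amer. Math. Soc. 317 (1990), 167--196.

\bibitem{KS} G.~Kasparov and G.~Skandalis, \emph{Groups acting on buildings, operator $K$-theory, and Novikov's conjecture}, $K$-Theory 4 (1991), 303--337.

\bibitem{Laf00} V.~Lafforgue, \emph{A proof of property (RD) for cocompact lattices of $\SL(3,\mathbb R)$ and $\SL(3,\C)$}, J. Lie Theory 10 (2000), 255--267.

\bibitem{Laf} V.~Lafforgue, \emph{$K$-th\'eorie bivariante pour les alg\`ebres de Banach et conjecture de Baum--Connes}, Invent. Math. 149 (2002), 1--95.

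\bibitem{MNPW} D.~Majda, G.~A.~Niblo, R.~Plymen and N.~Wright, \emph{Geometry and topology of the tempered Iwahori-spherical representations of a split semisimple $p$-adic group}, arXiv:2607.07525.

\bibitem{RRS} J.~Ramagge, G.~Robertson and T.~Steger, \emph{A Haagerup inequality for $\tilde A_1\times\tilde A_1$ and $\tilde A_2$ buildings}, Geom. Funct. Anal. 8 (1998), 702--731.

\bibitem{Tal} M.~Talbi, \emph{In\'egalit\'e de Haagerup et g\'eom\'etrie des immeubles}, thesis, Universit\'e Lyon 1, 2001.

\bibitem{TW} T.~Titz Mite and S.~Witzel, \emph{Non-residually finite $\tilde C_2$-lattices}, preprint, 2025.

\bibitem{Val} A.~Valette, \emph{Introduction to the Baum--Connes conjecture}, Birkh\"auser, 2002.

\end{thebibliography}

\noindent{\bf Keywords:} Baum--Connes conjecture, $p$-adic groups, lattices, Euclidean buildings, extended quotient, Haagerup inequality, $K$-theory

\medskip

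\noindent{\bf MSC2020:} 19K35, 46L80, 20E42, 22E40

\end{document}
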